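\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf R}
\newcommand{\p}{\partial}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\isom}{\mathrm{Isom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\GG}{\overline{G}}
\newcommand{\YY}{\overline{Y}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Bicombings at infinity and cocycle superrigidity]{Bicombings at infinity for rank one Kazhdan groups and cocycle superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be $\Sp(n,1)$ with $n\geq 2$, or $F_4^{-20}$. Using an averaged bicombing of the sphere at infinity, we show that every measurable cocycle over an ergodic probability measure preserving action of $G$, with values in any locally compact second countable group, is cohomologous to a square integrable one. It follows that Zimmer's cocycle superrigidity theorem holds for $G$ and its lattices with no integrability hypothesis. We deduce that a countable group measure equivalent to a lattice in $G$ is, up to a finite kernel, a lattice in the adjoint group of $G$.
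\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\noindent
\textbf{1.1.} Let $G$ be $\Sp(n,1)$ with $n\geq 2$, or $F_4^{-20}$. Let $M=G/K$ be its symmetric space, with base point $o$ and with sectional curvature ranging over $[-4,-1]$. Any two points of the sphere $S_t$ of radius $t$ about $o$ can be joined inside $S_t$ by a path of length $O(e^t)$. On the other hand, a theorem of Kostant implies that in every ergodic probability measure preserving action of $G$, the averages over $S_t$ approach the mean at the rate $e^{-2t}$ or faster. \emph{We shall exploit the gap between these two exponents in order to remove the integrability hypotheses from the rigidity theory of $G$.}

Our construction resembles one of Mineyev, Monod and Shalom~\cite{MMS}, which builds on~\cite{Mineyev}. They join two ideal points of a hyperbolic graph by an \emph{average} of paths. Averaging makes the choice equivariant, and it gives exponential estimates that individual paths do not satisfy. These estimates come from an induction in which points are replaced by probability measures, the measures attached to nearby points having a definite overlap. In~\cite{MMS} the ideal bicombing is placed on the target of a homomorphism. We place one on the source, and we let its paths run along the boundary.

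\begin{defn}
\label{def_bic}
A {\sf horizontal ideal bicombing} of $M$ is a Borel map $q$ from $(\p M)^2$ to the probability measures on the space of paths $[0,1]\to\p M$ such that, for all $\xi,\zeta\in\p M$ and $q[\xi,\zeta]$-almost every path $\beta$:
\begin{itemize}
\item[(i)] $\beta(0)=\xi$ and $\beta(1)=\zeta$.
\item[(ii)] For every $t>0$, the radial projection of $\beta$ to $S_t$ is $(\pi\sinh t)$-Lipschitz.
\end{itemize}
\end{defn}

A $K$-equivariant such bicombing is easily constructed (Proposition~\ref{prop_bic}). Projected to $S_t$ and averaged over its endpoints, it spreads a mass of order $e^t$ evenly over the sphere. As an operator on square integrable functions of mean zero, it therefore has norm $O(e^{-t})$.

\medskip

\noindent
\textbf{1.2.} Our main result turns this estimate into a statement about arbitrary cocycles (the terminology is fixed in Section~\ref{sec_notation}). Set $\kappa=2$ for $\Sp(n,1)$ and $\kappa=6$ for $F_4^{-20}$.

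\begin{thm}
\label{thm_int}
Let $\Lambda$ be $G$ or a lattice in $G$, with an ergodic measure preserving action on a probability space $(X,\mu)$. Let $H$ be a locally compact second countable group with a continuous left invariant pseudometric $d$. Then every measurable cocycle $X\times\Lambda\to H$ is cohomologous to a cocycle $c$ such that
$$\int_X\ \sup_{g\in Q}\, d\big(e,c(x,g)\big)^p\,d\mu(x)<\infty$$
for every compact set $Q\subseteq \Lambda$ and every $0<p<2\kappa$. In particular, $c$ is square integrable.
\end{thm}

Nothing is assumed about the geometry of $H$. It can be a linear group, or any finitely generated group with a word metric.

\medskip

\noindent
\textbf{1.3.} The motivation for Theorem~\ref{thm_int} is a gap in the theory of superrigidity. In higher rank, Zimmer~\cite{Zimmer80,Zimmer} extended Margulis' theorem from homomorphisms to all measurable cocycles. For lattices in $G$, superrigidity of homomorphisms was proved with harmonic maps by Corlette~\cite{Corlette} and by Gromov and Schoen~\cite{GS}. Corlette and Zimmer~\cite{CZ}, and in greater generality Fisher and Hitchman~\cite{FH}, carried that method over to cocycles. A harmonic map argument has to start from a map of finite energy, and accordingly their theorems assume that the cocycle is square integrable. To our knowledge, it has remained open whether this assumption can be dropped. We show that it can:

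\begin{thm}
\label{thm_super}
Let $\Lambda$ and $X$ be as above. Let $\Bbbk$ be a local field of characteristic zero, $\mathbf H$ a connected adjoint $\Bbbk$-simple algebraic group and $c:X\times \Lambda\to \mathbf H(\Bbbk)$ a measurable cocycle. Assume that $c$ is not cohomologous to a cocycle ranging in a compact subgroup, nor to one ranging in the $\Bbbk$-points of a proper algebraic subgroup.

Then $\Bbbk$ is Archimedean and $c$ is cohomologous to $(x,g)\mapsto\varrho(g)$ for a continuous homomorphism $\varrho:G\to\mathbf H(\Bbbk)$.
\end{thm}

\medskip

\noindent
\textbf{1.4.} Integrability is harmless for the derivative cocycle of a smooth action on a compact manifold, but the cocycles of measured group theory come with no bound at all. A {\sf coupling} of two unimodular locally compact second countable groups is a non-zero measure space with commuting measure preserving actions of the two groups, such that for each action the space is isomorphic to the product of the group with a finite measure space. The groups are {\sf measure equivalent} if they admit a coupling. Let $\GG=\isom(M)$, which is the quotient of $G$ by its centre.

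\begin{thm}
\label{thm_taut}
The group $\GG$ is {\sf taut}: for every coupling $\Omega$ of $\GG$ with itself there is an essentially unique measurable map $\Phi:\Omega\to\GG$ such that $\Phi(g\omega g')=g\Phi(\omega)g'$ for all $g,g'\in\GG$ and almost all $\omega$.
\end{thm}

\begin{cor}
\label{cor_ME}
A countable group is measure equivalent to a lattice in $G$ if and only if it admits a homomorphism with finite kernel onto a lattice in $\GG$.
\end{cor}

The higher rank analogue is a theorem of Furman~\cite{Furman}. In rank one, the closest earlier work is that of Bader, Furman and Sauer~\cite{BFS}, who introduced tautness. They prove these statements for \emph{integrable} couplings of the isometry groups of real hyperbolic spaces of dimension at least three. They also observe that~\cite{CZ,FH} give them for \emph{square integrable} couplings of $\GG$. Corollary~\ref{cor_ME} has no such restriction. Since cocompact lattices of $G$ are hyperbolic, it determines the whole measure equivalence class of certain hyperbolic groups.

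\medskip

\noindent
\textbf{1.5.} Three comments on the proofs are in order.

\smallskip\noindent
\textbf{a)} The resemblance to~\cite{Mineyev,MMS} is described in~1.1; none of their theorems is used. Averaging over a family of curves is also a classical way to prove Poincar\'e inequalities, see~\cite{Semmes}, and inequality~(\ref{eq_dom}) below is modelled on Haj\l asz's definition of Sobolev functions~\cite{Hajlasz}.

\smallskip\noindent
\textbf{b)} The new ingredient is Theorem~\ref{thm_int}. The passage from there to Theorem~\ref{thm_super} follows the method of~\cite{Corlette,GS,CZ,KS97,FH}. We include it in order to treat all lattices and the non-Archimedean targets at once. The passage to Corollary~\ref{cor_ME} is that of~\cite{Furman,BFS}.

\smallskip\noindent
\textbf{c)} The bicombing is used twice. The first use produces moments of every order $p<2$, which just falls short of what harmonic maps require. The second use raises the order to $p<2\kappa$.

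\medskip

\noindent
\textbf{1.6.} The groups $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ have no uniform spectral gap, and our argument does not decide whether their adjoint groups are taut. It also uses more than property~(T), since the size of the gap matters. This suggests a question: \emph{Which Kazhdan groups have the property that all their cocycles are cohomologous to integrable ones?}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation}
\label{sec_notation}

Probability spaces are standard, and groups act on them on the right by Borel measure preserving actions. We write $d_M$ for the distance of $M$ and $|h|=d(e,h)$ for $h\in H$. The open ball in $H$ of centre $h$ and radius $R$ is $B(h,R)$.

For $t\geq 0$, let $\sigma_t$ be the bi-$K$-invariant probability measure on $\{g\in G: go\in S_t\}$. It operates on functions on a $G$-space $X$ by $\sigma_tf(x)=\int f(xg)\,d\sigma_t(g)$. The function $\sigma_t f$ is $K$-invariant. If $f$ is itself $K$-invariant, then $f_x(go):=f(xg)$ defines a function $f_x$ on $M$, whose mean over $S_t$ is $\sigma_tf(x)$. Since $(G,K)$ is a Gelfand pair, bi-$K$-invariant measures commute under convolution.

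\begin{prop}[Kostant~\cite{Kostant}]
\label{prop_gap}
There is a constant $C_0$ such that for every ergodic $G$-space $(X,\mu)$, every $f\in L^2(X)$ and every $t\geq 0$,
$$\Big\|\sigma_tf-\int f\,d\mu\Big\|_2\leq C_0\,e^{-\kappa t}\,\|f\|_2.$$
\end{prop}

\begin{proof}[About the proof]
The normalisation matters, so we recall the numbers. The root multiplicities $(m_1,m_2)$ are $(4n-4,3)$, respectively $(8,7)$, and $\rho=m_1/2+m_2$. By~\cite{Kostant}, the non-constant positive definite spherical functions are the $\phi_\lambda$ with $\lambda\in i\R$ or $\lambda\in[-\lambda_0,\lambda_0]$, where $\lambda_0=m_1/2+1$. On $S_t$ they satisfy $|\phi_\lambda|\leq\phi_{\lambda_0}\leq C_0e^{-(\rho-\lambda_0)t}$, and $\rho-\lambda_0=m_2-1=\kappa$. Now apply the spectral theorem to the $K$-invariant vectors of mean zero.
\end{proof}

A {\sf cocycle} is a Borel map $c:X\times\Lambda\to H$ such that, for all $g,g'$ and almost all $x$,
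$$c(x,gg')=c(x,g)\,c(xg,g').$$
The cocycles {\sf cohomologous} to $c$ are those of the form $b(x)^{-1}c(x,g)b(xg)$ with $b:X\to H$ Borel. After discarding an invariant null set and changing each $c(\cdot,g)$ on a null set, we may and shall assume that the cocycle identity holds everywhere~\cite[B.8, B.9]{Zimmer}.

A measurable map $\theta$ from $X$ to a standard Borel $H$-space is {\sf equivariant} if $\theta(x)=c(x,g)\theta(xg)$ for all $g$ and almost all $x$. Replacing $\theta(x)$ by the essential value of $g\mapsto c(x,g)\theta(xg)$, one can arrange that this holds for all $g$ and all $x$ in an invariant conull set.

Let $c$ be a cocycle of a lattice $\Gamma<G$, and choose a Borel set $D$ with $G=\bigsqcup_{\gamma\in\Gamma}\gamma D$. The {\sf induced} $G$-space is $\widetilde X=X\times D$. If $s\in D$ and $sg=\gamma s'$ with $s'\in D$, the action and the induced cocycle are given by $(x,s)g=(x\gamma,s')$ and $\tilde c((x,s),g)=c(x,\gamma)$. This action is ergodic if the $\Gamma$-action on $X$ is. One recovers $c$ on each slice $X\times\{s\}$, because
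\begin{equation}
\label{eq_slice}
(x,s)\,s^{-1}\gamma s=(x\gamma,s),\qquad \tilde c\big((x,s),s^{-1}\gamma s\big)=c(x,\gamma).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Horizontal Bicombing and Exponential Decay}

In this section and the next, $X$ is an ergodic $G$-space and $c:X\times G\to H$ is a cocycle, with $(H,d)$ as in Theorem~\ref{thm_int}.

\subsection{The bicombing}

\begin{prop}
\label{prop_bic}
The space $M$ admits a $K$-equivariant horizontal ideal bicombing.
\end{prop}

\begin{proof}
Identify $\p M$ with the unit sphere of $T_oM$. A unit vector $v$ lies in a unique quaternionic, respectively octonionic, line $\ell(v)$, which is a proper subspace of $T_oM$. Any two unit vectors $v_1\in\ell(v)$ and $v_2\perp\ell(v)$ are tangent to a totally geodesic plane of curvature $-1$.

Given unit vectors $v,v'$, write $v'=(\cos\vartheta)v_1+(\sin\vartheta)v_2$ with $v_1,v_2$ as above and $0\leq\vartheta\leq\pi/2$. When $v_1$ or $v_2$ is not determined, make a Borel choice. Let $\beta[v,v']$ be the path of constant speed which rotates $v$ to $v_2$ in the plane spanned by $v,v_2$, and then rotates $v_2$ to $v'$ in the plane spanned by $v_1,v_2$. The total angle is at most $\pi$. In curvature $-1$, an arc of angle $\alpha$ on a circle of radius $t$ has length $\alpha\sinh t$. Thus $\beta[v,v']$ satisfies both conditions of Definition~\ref{def_bic}.

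Now let $q[v,v']$ be the law of $k^{-1}\beta[kv,kv']$, where $k\in K$ is distributed according to Haar measure.
\end{proof}

Let $\nu_*$ be the normalised Haar measure of $\{g\in G:d_M(o,go)\leq 1\}$. It is bi-$K$-invariant, and $go\mapsto g\nu_*$ is norm continuous. We fix $0<\eta\leq 1$ such that $|g\nu_*(A)-\nu_*(A)|\leq 1/2$ for all Borel sets $A$ whenever $d_M(o,go)\leq\eta$, and we set
$$N(t)=\lceil \pi e^t/\eta\rceil.$$

\begin{cor}
\label{cor_chain}
For every $t\geq 0$ there is a random sequence $z_0,\ldots,z_N$ in $S_t$, with $N=N(t)$, such that:
\begin{itemize}
\item[(i)] $d_M(z_i,z_{i+1})\leq\eta$ for all $i<N$.
\item[(ii)] Each $z_i$ is uniformly distributed on $S_t$.
\item[(iii)] The points $z_0$ and $z_N$ are independent.
\end{itemize}
\end{cor}

\begin{proof}
Choose $\xi,\zeta\in\p M$ independently and uniformly, then choose $\beta$ according to $q[\xi,\zeta]$, and let $z_i$ be the projection of $\beta(i/N)$ to $S_t$. Properties (i) and (iii) follow from Definition~\ref{def_bic}. By equivariance of $q$ the law of $z_i$ is $K$-invariant, and $K$ is transitive on $S_t$.
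\end{proof}

\subsection{Measures in place of points}

Call a measure $\nu$ on $G$ {\sf admissible} if $\nu=\sigma*\nu_*$ for some bi-$K$-invariant probability measure $\sigma$. For $x\in X$ and $z=go\in M$, let $m_x(z,\nu)\in\Prob(H)$ be the image of $g\nu$ under the map $c(x,\cdot)$. The cocycle identity gives
\begin{equation}
\label{eq_equiv}
m_x(go,\nu)=c(x,g)\,m_{xg}(o,\nu).
\end{equation}
By the definition of convolution,
\begin{equation}
\label{eq_mean}
m_x(o,\sigma_t*\nu)\ \text{ is the mean of }\ m_x(z,\nu)\ \text{ over }\ z\in S_t.
\end{equation}
Since we also have $\nu=\nu_*{*}\,\sigma$, the choice of $\eta$ implies, for every admissible $\nu$ and every Borel set $A\subseteq H$,
\begin{equation}
\label{eq_overlap}
\big|m_x(z,\nu)(A)-m_x(z',\nu)(A)\big|\leq 1/2\qquad\text{if } d_M(z,z')\leq\eta.
\end{equation}

We say that $h\in H$ is an {\sf $(R,\delta)$-centre} of $m\in\Prob(H)$ if $m(B(h,R))>1-\delta$. The set of such centres is open, so they can be sought in a fixed countable dense subset of $H$. This makes the sets and the choices of centres below Borel.

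\begin{lem}
\label{lem_prop}
Let $\nu$ be admissible, let $\delta\leq 1/4$ and let $z_0,\ldots,z_N\in M$ satisfy $d_M(z_i,z_{i+1})\leq\eta$. Suppose that $h_i$ is an $(R,\delta)$-centre of $m_x(z_i,\nu)$ for each $i$. Then $d(h_i,h_{i+1})<2R$, and $h_0$ is a $((2N+1)R,\delta)$-centre of $m_x(z_N,\nu)$.
\end{lem}

\begin{proof}
The measure $m_x(z_i,\nu)$ gives mass more than $3/4$ to $B(h_i,R)$ and, by~(\ref{eq_overlap}), mass more than $1/4$ to $B(h_{i+1},R)$. Hence these two balls meet. It follows that $B(h_N,R)\subseteq B(h_0,(2N+1)R)$.
\end{proof}

\subsection{Induction on scales}

The following proposition extracts a rate of decay from the mere measurability of $c$.

\begin{prop}
\label{prop_scales}
There are admissible measures $\nu_j$, numbers $R_j\geq 1$, $K$-invariant Borel sets $E_j\subseteq X$ and Borel maps $b_j:E_j\to H$, for $j\geq 0$, with the following properties.
\begin{itemize}
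\item[(i)] For $x\in E_j$, the point $b_j(x)$ is an $(R_j,1/4)$-centre of $m_x(o,\nu_j)$.
\item[(ii)] For $x\in E_j\cap E_{j+1}$, we have $d(b_j(x),b_{j+1}(x))\leq 2R_{j+1}$.
\item[(iii)] $R_j\leq e^{j^2/2+o(j^2)}$ and $\mu(X\setminus E_j)\leq e^{-j^2+o(j^2)}$.
\end{itemize}
\end{prop}

\begin{proof}
We begin with the constants. Two of them, $T\geq 1$ and $R_0\geq 1$, will be chosen below, in this order. Set
$$t_j=T+j,\qquad N_j=N(t_j),\qquad \tau_j=\frac1{16(j+1)^2}.$$
Starting from $\nu_0=\nu_*$ and $\delta_0=1/8$, define
$$\nu_{j+1}=\sigma_{t_j}*\nu_j,\qquad R_{j+1}=(2N_j+1)R_j,\qquad \delta_{j+1}=\delta_j+\tau_j.$$
Then $\delta_j<1/4$ for all $j$. Let $A_j$ be the set of those $x$ for which $m_x(o,\nu_j)$ has an $(R_j,\delta_j)$-centre, and let $b_j(x)$ be such a centre. Let $f^j$ be the indicator function of $X\setminus A_j$ and $\varepsilon_j=\mu(X\setminus A_j)$. By~(\ref{eq_equiv}), the set $A_j$ is $K$-invariant, and $m_x(z,\nu_j)$ has an $(R_j,\delta_j)$-centre if and only if $f^j_x(z)=0$.

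\smallskip

\textbf{(a)} We claim that
\begin{equation}
\label{eq_step}
(N_j+1)\,\sigma_{t_j}f^j(x)\leq\tau_j\quad\Longrightarrow\quad x\in A_{j+1}.
\end{equation}
Let $z_0,\ldots,z_{N_j}$ be the random sequence of Corollary~\ref{cor_chain} on $S_{t_j}$. The expected number of indices $i$ with $f^j_x(z_i)=1$ is $(N_j+1)\sigma_{t_j}f^j(x)$. So with probability at least $1-\tau_j$ there is no such index. By Fubini's theorem we can fix a value of $z_0$ conditionally on which this event still has probability at least $1-\tau_j$, and $z_{N_j}$ is still uniform on $S_{t_j}$.

Let $h$ be an $(R_j,\delta_j)$-centre of $m_x(z_0,\nu_j)$. On the above event, Lemma~\ref{lem_prop} shows that $m_x(z_{N_j},\nu_j)$ gives mass more than $1-\delta_j$ to $B(h,R_{j+1})$. By~(\ref{eq_mean}),
$$m_x(o,\nu_{j+1})\big(B(h,R_{j+1})\big)\geq(1-\tau_j)(1-\delta_j)>1-\delta_{j+1}.$$
This proves~(\ref{eq_step}).

\smallskip

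\textbf{(b)} Next we estimate $\varepsilon_j$. Fix $C_1$ with $N(t)+1\leq C_1e^t$ for all $t\geq 0$, and suppose that
\begin{equation}
\label{eq_small}
C_1e^{t_j}\varepsilon_j\leq\tau_j/2.
\end{equation}
By~(\ref{eq_step}), every $x\notin A_{j+1}$ then satisfies $\sigma_{t_j}f^j(x)-\varepsilon_j>\tau_j/(2C_1e^{t_j})$. We have $\|f^j\|_2^2=\varepsilon_j$ and $\kappa\geq 2$. Therefore Chebyshev's inequality and Proposition~\ref{prop_gap} give
\begin{equation}
\label{eq_rec}
\varepsilon_{j+1}\leq\Big(\frac{2C_1e^{t_j}}{\tau_j}\Big)^2C_0^2\,e^{-4t_j}\,\varepsilon_j= C_2\,(j+1)^4e^{-2t_j}\,\varepsilon_j,
\end{equation}
where $C_2$ depends neither on $T$ nor on $R_0$.

Choose $T$ so that $C_2(j+1)^4e^{-2(T+j)}\leq 1/12$ for all $j$. Since $\tau_{j+1}\geq\tau_j/4$ and $e^{t_{j+1}}\leq 3e^{t_j}$, condition~(\ref{eq_small}) for $j$ now implies the same condition for $j+1$. As $R_0\to\infty$, the set $A_0$ increases to $X$. We can thus choose $R_0$ so that~(\ref{eq_small}) holds for $j=0$. Then~(\ref{eq_rec}) holds for all $j$, and taking products we obtain
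\begin{equation}
\label{eq_rates}
\varepsilon_j\leq e^{-j^2+O(j\log j)},\qquad R_j\leq e^{j^2/2+O(j)}.
\end{equation}

\smallskip

\textbf{(c)} It remains to link consecutive scales, which we do along radii. Let
$$E_j=\Big\{x\in X:\ \sum_{i=0}^{N_j}\sigma_{it_j/N_j}f^j(x)\leq 1/4\Big\}.$$
This set is $K$-invariant. The term $i=0$ is $f^j(x)$, so $E_j\subseteq A_j$ and (i) holds. By Markov's inequality $\mu(X\setminus E_j)\leq 4(N_j+1)\varepsilon_j$, which together with~(\ref{eq_rates}) gives~(iii).

Let $x\in E_j\cap E_{j+1}$. Choose $z\in S_{t_j}$ uniformly and cut the segment $[o,z]$ into $N_j$ equal parts; they have length at most $\eta$. With probability at least $3/4$, the function $f^j_x$ vanishes at all $N_j+1$ subdivision points. By Lemma~\ref{lem_prop} and~(\ref{eq_mean}), the measure $m_x(o,\nu_{j+1})$ gives mass at least $9/16$ to $B(b_j(x),R_{j+1})$. It also gives mass at least $3/4$ to $B(b_{j+1}(x),R_{j+1})$. These two balls therefore meet, which proves~(ii).
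\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An Integrable Cocycle}

\subsection{Selecting a scale}

We say that a $K$-invariant Borel function $w:X\to[0,\infty]$ {\sf dominates} the cocycle $c$ if
\begin{equation}
\label{eq_dom}
|c(x,g)|\leq w(x)+w(xg)\qquad\text{whenever } d_M(o,go)\leq\eta.
\end{equation}
Every $g\in G$ is a product of at most $1+d_M(o,go)/\eta$ elements that move $o$ by at most $\eta$. So in this case, for all $p\geq 1$,
\begin{equation}
\label{eq_loc}
\big\|\,|c(\cdot,g)|\,\big\|_p\leq 2\big(1+d_M(o,go)/\eta\big)\|w\|_p.
\end{equation}

\begin{lem}
\label{lem_select}
Let $\nu_j,R_j,E_j,b_j$ be data as in Proposition~\ref{prop_scales}, satisfying {\upshape(i)} and {\upshape(ii)} but not necessarily {\upshape(iii)}. Put $\overline R_j=R_0+\cdots+R_j$. Let $p_0>0$ and suppose that
$$\sum_j \overline R_{j+1}^{\,p}\ \mu(X\setminus E_j)<\infty\qquad\text{for all } 0<p<p_0.$$
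Then $c$ is cohomologous to a cocycle dominated by a function that lies in $L^p(X)$ for all $0<p<p_0$.
\end{lem}

\begin{proof}
Let $J(x)$ be the least $j$ such that $x\in E_i$ for all $i\geq j$. This function is $K$-invariant, and it is finite almost everywhere by the Borel--Cantelli lemma. Set
$$b(x)=b_{J(x)}(x),\qquad w(x)=4\overline R_{J(x)},$$
with $b=e$ and $w=\infty$ where $J=\infty$. Since $\{J=j+1\}\subseteq X\setminus E_j$, we have $w\in L^p$ for $p<p_0$.

Let $d_M(o,go)\leq\eta$ and $j=\max\{J(x),J(xg)\}$, which we may assume finite. By (i), (\ref{eq_equiv}) and Lemma~\ref{lem_prop},
$$d\big(b_j(x),\,c(x,g)b_j(xg)\big)\leq 2R_j.$$
One of the two distances $d(b(x),b_j(x))$ and $d(b(xg),b_j(xg))$ is zero, and the other is at most $2\overline R_j$ by~(ii). Therefore
$$|b(x)^{-1}c(x,g)b(xg)|\leq 4\overline R_j\leq w(x)+w(xg).\qedhere$$
\end{proof}

Combining this with Proposition~\ref{prop_scales}(iii), we obtain:

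\begin{cor}
\label{cor_first}
Every cocycle is cohomologous to a cocycle dominated by a function that lies in $L^p(X)$ for all $0<p<2$.\hfill\qedsymbol
\end{cor}

\subsection{Improving the exponent}

So far the paths of the bicombing had to avoid the bad sets altogether. Now that the cocycle is integrable, we can integrate along them instead.

\begin{prop}
\label{prop_second}
Every cocycle is cohomologous to a cocycle dominated by a function that lies in $L^r(X)$ for all $0<r<2\kappa$.
\end{prop}

\begin{proof}
We may assume that $c$ is dominated by a function $w$ as in Corollary~\ref{cor_first}. By the cocycle identity,
\begin{equation}
\label{eq_dom2}
d\big(c(x,g),c(x,g')\big)\leq w(xg)+w(xg')\qquad\text{if } d_M(go,g'o)\leq\eta.
\end{equation}
By~(\ref{eq_loc}), the function $v(x)=w(x)+\int|c(x,g)|\,d\nu_*(g)$ lies in $L^p$ for all $p<2$. Put $a=1+\int v\,d\mu$. We shall apply Lemma~\ref{lem_select} to new data, namely
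$$t_j=j\eta,\qquad N_j=N(t_j),\qquad \nu_j=\sigma_{t_j}*\nu_*,$$
$$R_j=20aN_j,\qquad E_j=\{x:\sigma_{t_j}v(x)\leq a\}.$$

Let $x\in E_j$. Take the random sequence $(z_i)$ of Corollary~\ref{cor_chain} on $S_{t_j}$, and choose $g_i$ uniformly in the coset $\{g:go=z_i\}$, independently for each $i$. Each $g_i$ has law $\sigma_{t_j}$, and $g_0,g_{N_j}$ are independent. Summing~(\ref{eq_dom2}) along the sequence and taking expectations, we find
$$\iint d\big(c(x,g),c(x,g')\big)\,d\sigma_{t_j}(g)\,d\sigma_{t_j}(g')\leq 2N_j\,\sigma_{t_j}w(x)\leq 2aN_j.$$
We can therefore choose $b_j(x)$ in our countable dense subset of $H$ so that
\begin{equation}
\label{eq_bj}
\int d\big(b_j(x),c(x,g)\big)\,d\sigma_{t_j}(g)\leq 3aN_j.
\end{equation}
Since $d(c(x,g),c(x,gg'))=|c(xg,g')|$, it follows that
$$\int d\big(b_j(x),c(x,g)\big)\,d\nu_j(g)\leq 3aN_j+\sigma_{t_j}v(x)\leq R_j/5.$$
Markov's inequality now gives condition~(i).

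Let $x\in E_j\cap E_{j+1}$. Moving along radii, we can couple $\sigma_{t_j}$ and $\sigma_{t_{j+1}}$ by pairs $(g,g')$ with $d_M(go,g'o)=\eta$. Then (\ref{eq_dom2}) and~(\ref{eq_bj}) give condition~(ii):
$$d\big(b_j(x),b_{j+1}(x)\big)\leq 3aN_j+2a+3aN_{j+1}\leq R_{j+1}.$$

Finally, the operator $f\mapsto\sigma_tf-\int f\,d\mu$ has norm at most $2$ on $L^1$ and at most $C_0e^{-\kappa t}$ on $L^2$. By the Riesz--Thorin theorem, its norm on $L^p$ is $O(e^{-2\kappa(1-1/p)t})$ for $1<p<2$. Hence
$$\mu(X\setminus E_j)\leq\Big\|\sigma_{t_j}v-\int v\,d\mu\Big\|_p^p=O\big(e^{-2\kappa(p-1)t_j}\big).$$
On the other hand $\overline R_{j+1}=O(e^{t_j})$. Given $r<2\kappa$, choose $p<2$ with $2\kappa(p-1)>r$. Then $\sum_j\overline R_{j+1}^{\,r}\,\mu(X\setminus E_j)$ converges, and Lemma~\ref{lem_select} applies.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm_int}]
Suppose first that $\Lambda=G$. By Proposition~\ref{prop_second} and~(\ref{eq_loc}), we may assume that the $L^p$-norm of $|c(\cdot,g)|$ is locally bounded in $g$ for every $1\leq p<2\kappa$. The set of $x$ for which $|c(x,\cdot)|$ is locally integrable on $G$ is invariant and conull, and we restrict to it.

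Choose a Borel map $b:X\to H$ such that $b(x)$ minimises, up to an error of $1$, the function $h\mapsto\int d(h,c(x,g'))\,d\nu_*(g')$. By left invariance, $c(x,g)b(xg)$ does the same for the function $h\mapsto\int d(h,c(x,gg'))\,d\nu_*(g')$. Comparing with $h=e$, we get
$$|c(x,g)b(xg)|\leq 1+2\int|c(x,gg')|\,d\nu_*(g').$$
Let $Q$ be a compact set containing $e$ and $Q'=Q\cdot\mathrm{supp}\,\nu_*$. For $g\in Q$ the right hand side is at most
$$W_Q(x)=1+C\int_{Q'}|c(x,g')|\,dg',$$
where $C$ depends only on the Haar measure. Thus $|b(x)^{-1}c(x,g)b(xg)|\leq 2W_Q(x)$ for all $g\in Q$. By Minkowski's inequality $W_Q\in L^p$ for $p<2\kappa$, as required.

If $\Lambda$ is a lattice, apply the above to the induced cocycle. This gives a map $b$ and functions $W_Q$ on $X\times D$. For almost every $s\in D$, the function $W_Q(\cdot,s)$ lies in $L^p(X)$ for all $p<2\kappa$ and all $Q$ in a countable exhaustion of $G$. By~(\ref{eq_slice}), the cocycle $b(x,s)^{-1}c(x,\gamma)b(x\gamma,s)$ then has the required property.
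\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Superrigidity and Measure Equivalence}

Let $Y$ be a symmetric space of non-compact type or a locally finite Bruhat--Tits building, and let $\YY=Y\sqcup\p Y$ be its visual compactification. Suppose that $H$ acts continuously and properly on $Y$ by isometries. We fix $y_0\in Y$ and use the pseudometric $d(h,h')=d_Y(hy_0,h'y_0)$ on $H$.

A cocycle $c:X\times\Lambda\to H$ is called {\sf elementary} if there is an equivariant map $X\to\Prob(\YY)$. An {\sf equivariant family} is a measurable family of maps $u_x:M\to Y$ such that, for all $g\in\Lambda$ and almost all $x$,
\begin{equation}
\label{eq_family}
u_x(gz)=c(x,g)\,u_{xg}(z)\qquad(z\in M).
\end{equation}
We shall prove the following geometric form of Theorem~\ref{thm_super}.

\begin{thm}
\label{thm_geom}
Let $\Lambda$ be $G$ or a lattice in $G$, let $X$ be an ergodic $\Lambda$-space and let $c:X\times\Lambda\to H$ be a non-elementary cocycle. Then $Y$ is a symmetric space, and there is an equivariant family of non-constant totally geodesic maps $M\to Y$.
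\end{thm}

\subsection{Harmonic maps}

Fix a torsion-free cocompact lattice $\Gamma_0<G$, a bounded fundamental domain $F\subseteq M$, and a smooth compactly supported function $\varphi\geq 0$ on $M$ with $\sum_{\gamma\in\Gamma_0}\varphi\circ\gamma=1$.

We use the Sobolev maps of Korevaar and Schoen~\cite{KS93}. Their energy is convex, and is lower semicontinuous for $L^2$-convergence. The Dirichlet problem on a ball has a unique solution. {\sf Harmonic} maps, that is, local minimisers of the energy, are locally Lipschitz, and they are smooth when $Y$ is a manifold. We also use that the barycentre map of $Y$ is $1$-Lipschitz for the $L^1$-Wasserstein distance~\cite{Sturm}.

\begin{prop}
\label{prop_harm}
Let $X$ be an ergodic $\Gamma_0$-space and $c$ a non-elementary cocycle with $|c(\cdot,\gamma)|\in L^2(X)$ for all $\gamma\in\Gamma_0$. Then there is an equivariant family of harmonic maps such that
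$$\mathcal E(u):=\int_X\int_M\varphi\,|du_x|^2\,dz\,d\mu(x)<\infty.$$
\end{prop}

\begin{proof}
An equivariant family is determined by its restriction to $X\times F$. We can thus view $\mathcal E$ as a function on the complete CAT(0) space $L^2(X\times F,Y)$, with value $\infty$ unless almost all $u_x$ are locally Sobolev. It is convex, and it is lower semicontinuous by Fatou's lemma. The function $\int_X|du_x|^2d\mu$ on $M$ is $\Gamma_0$-invariant, and $\mathcal E(u)$ is its integral over $\Gamma_0\backslash M$. In particular, its integral over any given ball is at most a constant times $\mathcal E(u)$.

The function $\mathcal E$ is not identically infinite. Indeed, let $u_x(z)$ be the barycentre of the points $c(x,\gamma)y_0$ with weights $\varphi(\gamma^{-1}z)$. This family is equivariant. On a given ball, both $d_Y(y_0,u_x)$ and the Lipschitz constant of $u_x$ are bounded by a constant times a finite sum of terms $|c(x,\gamma)|$.

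We claim that the sublevel sets of $\mathcal E$ are bounded. Suppose that $u^i$ is a sequence of bounded energy which tends to infinity. Let $y_i(x)$ be the barycentre of $u^i_x|_F$, so that $c(x,\gamma)y_i(x\gamma)$ is the barycentre of $u^i_x|_{\gamma F}$. By the Poincar\'e inequality on a ball containing $F\cup\gamma F$, the sequences
\begin{equation}
\label{eq_disp}
d_Y\big(u^i_x(z),y_i(x)\big)\qquad\text{and}\qquad d_Y\big(y_i(x),c(x,\gamma)y_i(x\gamma)\big)
\end{equation}
are bounded in $L^2(X\times F)$ and in $L^2(X)$ respectively. Put $f_i(x)=d_Y(y_0,y_i(x))$. Then $\|f_i\|_2\to\infty$, whilst $\|f_i(\cdot\,\gamma)-f_i\|_2$ stays bounded for each $\gamma$. Since $\Gamma_0$ has property~(T) and acts ergodically, $\|f_i-\int f_i\,d\mu\|_2$ is bounded. Hence $f_i\to\infty$ in measure.

Regard the maps $x\mapsto\delta_{y_i(x)}$ as elements of the dual of $L^1(X,C(\YY))$, and let $\theta:X\to\Prob(\YY)$ be a weak-$*$ limit point. Two sequences of $Y$ that tend to infinity at bounded distance from each other have the same limit points in $\YY$. So the second bound in~(\ref{eq_disp}) shows that $\psi(y_i(x))-\psi(c(x,\gamma)y_i(x\gamma))$ tends to zero in measure for every $\psi\in C(\YY)$. Thus $\theta$ is equivariant, which contradicts our assumption and proves the claim.

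In a complete CAT(0) space, a decreasing sequence of non-empty bounded closed convex sets has non-empty intersection. Hence $\mathcal E$ has a minimiser $u$. Let $B\subseteq M$ be a ball whose closure embeds in $\Gamma_0\backslash M$. Replace each $u_x|_B$ by the solution of the Dirichlet problem with the same boundary values, and modify $u$ on the translates $\gamma B$ according to~(\ref{eq_family}). This lowers $\mathcal E$ unless almost every $u_x$ already minimises the energy on $B$. Countably many such balls cover $M$, so almost every $u_x$ is harmonic.
\end{proof}

We need two known local results. The first is the pointwise form of Corlette's Bochner formula.

\begin{prop}[{\cite[\S3]{Corlette}}]
\label{prop_Bochner}
There is a constant $a>0$ with the following property. To every smooth harmonic map $u$ from an open subset of $M$ to a Euclidean space or to a symmetric space of non-compact type one can associate a vector field $V(u)$ such that
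$$|V(u)|\leq|du|\,|\nabla du|,\qquad \dv V(u)\geq a\,|\nabla du|^2.$$
The construction is local, commutes with $G$, and is unchanged by isometries of the target.
\end{prop}

\begin{proof}[About the proof]
Let $\omega$ be the $G$-invariant parallel $4$-form, respectively $8$-form, of $M$. In an orthonormal frame, put $\alpha=\sum e^i\wedge\omega\otimes du(e_i)$ and $\beta=\sum\iota_{e_i}\omega\otimes du(e_i)$. Since $\nabla du$ is symmetric and traceless,
$$d_\nabla^*\alpha=d_\nabla\beta=\sum_{i,j} e^i\wedge\iota_{e_j}\omega\otimes\nabla du(e_i,e_j).$$
Thus $|d_\nabla\beta|^2$ is the sum of $\langle\alpha,d_\nabla^2\beta\rangle$ and of the divergence of a field that is bilinear in $\alpha$ and $d_\nabla\beta$. Corlette shows that the first term is non-positive when the target has non-positive curvature operator. Moreover, the endomorphisms that annihilate $\omega$ form the holonomy algebra, so none of them is symmetric and non-zero. Hence $|d_\nabla\beta|$ is comparable to $|\nabla du|$.
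\end{proof}

The second result concerns a harmonic map $u$ to a building. A point is {\sf regular} if one of its neighbourhoods is mapped into an apartment. Near such a point $u$ is a smooth harmonic map to a Euclidean space, so that $|\nabla du|$ and $V(u)$ are defined.

\begin{prop}[{\cite[Theorem~6.4]{GS}}]
\label{prop_GS}
Let $u$ be a harmonic map from $M$ to a locally finite Bruhat--Tits building. The set of non-regular points has Hausdorff codimension at least two. On every compact domain there are Lipschitz functions $0\leq\psi_i\leq 1$ which vanish near that set, tend to $1$ outside it, and satisfy $\int|\nabla du|\,|\nabla\psi_i|\to 0$.\hfill\qedsymbol
\end{prop}

\begin{prop}
\label{prop_tg}
In the situation of Proposition~\ref{prop_harm}, the space $Y$ is symmetric and almost every $u_x$ is totally geodesic and non-constant.
\end{prop}

\begin{proof}
Fix $x$ such that $u_x$ is harmonic. If $Y$ is a building, take $\psi_i$ as in Proposition~\ref{prop_GS}; otherwise let $\psi_i=1$. Let $\chi$ be a smooth compactly supported function on $M$. Multiply the inequality of Proposition~\ref{prop_Bochner} by $\chi^2\psi_i$ and integrate by parts. The term containing $\nabla\psi_i$ tends to zero, because $u_x$ is locally Lipschitz. The Cauchy--Schwarz inequality and Fatou's lemma then give
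$$\int_M\chi^2|\nabla du_x|^2\leq 4a^{-2}\int_M|\nabla\chi|^2|du_x|^2.$$
Since $\mathcal E(u)<\infty$, it follows that $|\nabla du_x|^2$ and $|V(u_x)|$ are integrable on $X\times B$ for every ball $B$. Repeating the computation with $\varphi\psi_i$ and using dominated convergence, we get
$$a\int_M\varphi\,|\nabla du_x|^2\leq-\int_M\langle\nabla\varphi,V(u_x)\rangle.$$
Now integrate over $X$. By~(\ref{eq_family}), the vector field $\overline V=\int_XV(u_x)\,d\mu(x)$ is $\Gamma_0$-invariant. Therefore
$$\int_M\langle\nabla\varphi,\overline V\rangle=\int_F\Big\langle\nabla\sum_\gamma\varphi\circ\gamma,\ \overline V\Big\rangle=0,$$
and so $\nabla du_x=0$ for almost every $x$ (on the regular set, if $Y$ is a building).

If $u_x$ were constant for a set of $x$ of positive measure, it would be constant for almost all $x$ by ergodicity. This would give an equivariant map $X\to Y$, which is excluded. Now no open subset of $M$ carries a non-zero parallel $1$-form. So if $Y$ were a building, $du_x$ would vanish on the regular set and $u_x$ would be constant. Hence $Y$ is a symmetric space.
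\end{proof}

\subsection{Remaining proofs}

\begin{proof}[Proof of Theorem~\ref{thm_geom}]
Suppose first that $\Lambda=G$. The statement depends only on the cohomology class of $c$, so by Theorem~\ref{thm_int} we may assume that $c$ is square integrable. The lattice $\Gamma_0$ is ergodic on $X$ by Moore's theorem. The restriction of $c$ to $\Gamma_0$ is non-elementary, for a $\Gamma_0$-equivariant map $\theta:X\to\Prob(\YY)$ would yield the $G$-equivariant map
$$x\longmapsto\int_{G/\Gamma_0}c(x,g)\,\theta(xg)\,dg.$$
Propositions~\ref{prop_harm} and~\ref{prop_tg} now show that $Y$ is symmetric, and they provide a $\Gamma_0$-equivariant family $u$ of non-constant totally geodesic maps.

Define $u^g_x(z)=c(x,g)u_{xg}(g^{-1}z)$. This depends only on the coset $g\Gamma_0$, and
\begin{equation}
\label{eq_ug}
u_x^{hg}(hz)=c(x,h)\,u^g_{xh}(z)\qquad(h\in G).
\end{equation}
We claim that for almost every $x$, the map $u_x^g$ is essentially independent of $g$. Let $G$ act on the probability space $Z=X\times(G/\Gamma_0)^2$ by $(x,g,g')h=(xh,h^{-1}g,h^{-1}g')$. For $\zeta=(x,g,g')$, the function
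$$\Delta_\zeta(z)=d_Y\big(u_x^g(z),u_x^{g'}(z)\big)$$
is convex on $M$, and $\Delta_\zeta(ho)=\Delta_{\zeta h}(o)$ by~(\ref{eq_ug}). Fix a geodesic line through $o$. By Poincar\'e recurrence for the transvections along it, almost every $\Delta_\zeta$ has finite lower limit at both ends of the line, and so is constant on it. Using a countable dense set of such lines, we see that almost every $\Delta_\zeta$ is constant on $M$.

Suppose that this constant is positive. The images of a geodesic line under $u_x^g$ and $u_x^{g'}$ are then parallel lines, run through at the same speed, in a common flat of $Y$. Hence the endpoint of the ray from $u_x^g(z)$ through $u_x^{g'}(z)$ does not depend on $z$. This defines an equivariant map to $\p Y$ on the invariant set $\{\zeta:\Delta_\zeta>0\}$. If that set had positive measure, its fibres over $X$ would have constant positive measure by ergodicity. Pushing forward the normalised measures on the fibres would then show that $c$ is elementary. This proves the claim.

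By~(\ref{eq_ug}), the essential value of $g\mapsto u^g_x$ is defined on an invariant conull set, and there it satisfies~(\ref{eq_family}) for all elements of $G$. This settles the case $\Lambda=G$.

Now let $\Lambda$ be a lattice. The induced cocycle is non-elementary, because by~(\ref{eq_slice}) an equivariant map on $\widetilde X$ restricts to an equivariant map on almost every slice. The first case gives a family $\tilde u$ over $\widetilde X$. For almost every $s\in D$, the family $u_x(z)=\tilde u_{(x,s)}(s^{-1}z)$ is equivariant for $c$, again by~(\ref{eq_slice}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_super}]
The group $H=\mathbf H(\Bbbk)$ is not compact; let $Y$ be its symmetric space or its Bruhat--Tits building. We first check that $c$ is non-elementary. The boundary $\p Y$ is a finite union of invariant Borel sets, one for each type of facet at infinity. Each of them maps equivariantly to $H/P$ for some proper parabolic subgroup $P$. If $c$ were elementary, ergodicity would therefore give an equivariant map from $X$ to $\Prob(Y)$ or to some $\Prob(H/P)$.

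The action of $H$ on $\Prob(Y)$ is proper. On $\Prob(H/P)$ its orbits are locally closed, and each stabiliser is either compact or not Zariski dense~\cite[\S3.2]{Zimmer}. In both cases the cocycle reduction lemma~\cite[5.2.11]{Zimmer} shows that $c$ is cohomologous to a cocycle ranging in a stabiliser, contrary to our assumption.

By Theorem~\ref{thm_geom}, the field $\Bbbk$ is Archimedean and we have an equivariant family $u_x$ of non-constant totally geodesic maps. Since $G$ is simply connected, $u_x$ determines a unique continuous homomorphism $\varrho_x:G\to H$ which takes the transvections along any geodesic to the corresponding transvections along its image. It is non-trivial. Uniqueness and~(\ref{eq_family}) give
\begin{equation}
\label{eq_rho}
\varrho_x(gg'g^{-1})=c(x,g)\,\varrho_{xg}(g')\,c(x,g)^{-1}\qquad(g\in\Lambda,\ g'\in G).
\end{equation}
In particular, $\varrho_{xg}$ is conjugate to $\varrho_x$. By Whitehead's lemma the conjugacy classes of homomorphisms between the Lie algebras $\mathfrak g$ and $\mathfrak h$ are open, so there are countably many of them. By ergodicity almost all $\varrho_x$ lie in one class. After passing to a cohomologous cocycle, we may assume that $\varrho_x=\varrho$ does not depend on $x$.

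Now~(\ref{eq_rho}) says that $\varrho(g)^{-1}c(x,g)$ centralises $\varrho(G)$. Hence $c$ ranges in the normaliser of the $\Bbbk$-span $\mathfrak l$ of $d\varrho(\mathfrak g)$. This normaliser is algebraic, so it is all of $H$. Thus $\mathfrak l$ is a non-zero ideal of $\mathfrak h$, and $\mathfrak l=\mathfrak h$. As $\mathbf H$ is adjoint, the centraliser of $\varrho(G)$ is trivial. We conclude that $c(x,g)=\varrho(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_taut}]
We refer to~\cite[Appendix~A]{BFS} for the general facts on couplings used here. Write $\Omega=\GG\times X$, the left action being translation in the first factor. The right action has the form $(h,x)g=(h\,c(x,g),xg)$, where $\GG$ acts on $X$ preserving a finite measure and $c:X\times\GG\to\GG$ is a cocycle. It suffices to find a measurable map $x\mapsto u_x\in\GG$ with
\begin{equation}
\label{eq_taut}
u_x\,g=c(x,g)\,u_{xg},
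\end{equation}
for then $\Phi(h,x)=hu_x$ is as required. Equation~(\ref{eq_taut}) says that $c$ is cohomologous to the cocycle $(x,g)\mapsto g$, and this can be checked on ergodic components~\cite{FMW}. Since $\Omega$ decomposes into ergodic couplings, we may assume that $X$ is ergodic.

Take $Y=M$ and $H=\GG$. Suppose that $\theta:X\to\Prob(\overline M)$ is equivariant. The map $(h,x)\mapsto h\theta(x)$ is then right invariant and left equivariant. It descends to the quotient of $\Omega$ by the right action, which carries a finite measure invariant under the left action. Integrating, we obtain a $\GG$-invariant probability measure on $\overline M$, which is absurd. So $c$ is non-elementary.

Apply Theorem~\ref{thm_geom} to $c$, viewed as a cocycle of $G$. A non-constant totally geodesic map $M\to M$ is a surjective homothety, and its ratio is $1$ in view of the curvature. Thus $u_x\in\GG$, and~(\ref{eq_family}) is exactly~(\ref{eq_taut}).

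If $\Phi'$ is a second map as in the theorem, then $\Phi'\Phi^{-1}$ is right invariant, and it is left equivariant for conjugation. It therefore gives a conjugation invariant probability measure on $\GG$. The only such measure is the point mass at the identity~\cite[\S2]{BFS}, so $\Phi'=\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_ME}]
Theorem~2.1 of~\cite{BFS} states that a unimodular locally compact second countable group which is measure equivalent to a taut group admits a continuous homomorphism to it, with compact kernel and with closed image of finite covolume. A countable group measure equivalent to a lattice in $G$ is measure equivalent to $\GG$, so this applies by Theorem~\ref{thm_taut}. The kernel is finite. The image is countable and closed, hence discrete, and so it is a lattice. The converse holds because all lattices of $\GG$ are measure equivalent, and finite kernels do not affect measure equivalence.
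\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
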